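\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ric}{ric}

\begin{document}

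\title[Isospectral Metrics and Potentials in Small and Large Rank]{Isospectral Metrics and Potentials on Compact Simple Lie Groups of Small and Large Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{intro}

Two closed Riemannian manifolds are \emph{isospectral} if their Laplacians on functions have the same eigenvalues with the same multiplicities. By a \emph{$d$-parameter isospectral family} we mean a smooth family of metrics, indexed by an open ball in $\R^d$, in which any two members are isospectral and no two are locally isometric. Smooth functions $\phi,\psi$ on $(M,g)$ are \emph{isospectral potentials} if $\hbar^2\Delta+\phi$ and $\hbar^2\Delta+\psi$ have the same spectrum for all $\hbar\neq0$. They are \emph{congruent} if $\psi=\phi\circ F$ for an isometry $F$. A \emph{compact simple Lie group} is a compact connected Lie group whose Lie algebra is simple.

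We show that, up to local isomorphism, $SU(2)$ and possibly $SU(3)$ are the only compact simple Lie groups on which the spectrum distinguishes left-invariant metrics. We also deform such metrics isospectrally on every compact simple group of rank at least four. On the classical groups our deformations have asymptotically twice as many parameters as the earlier ones.

\begin{thm}\label{main}
Let $G$ be a compact simple Lie group of rank $\ell$.
\begin{enumerate}
\item[(a)] If $G$ is not locally isomorphic to $SU(2)$ or $SU(3)$, then it has two left-invariant metrics which are isospectral and not locally isometric. The same is true of $SU(2)\times SU(2)=S^3\times S^3$.
\item[(b)] If $\ell\geq4$, then $G$ has a $d$-parameter isospectral family of left-invariant metrics, with $d\geq1$ as in Table~\ref{dims}. In particular, $d=2,8,15,30$ for $F_4,E_6,E_7,E_8$.
\item[(c)] If $G$ is locally isomorphic to $SO(n)$, $SU(n)$ or $Sp(n)$, then it has such a family with $d=\dim G-O(n^{3/2})$ as $n\to\infty$.
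\end{enumerate}
In each case the metrics can be taken arbitrarily close to a bi-invariant metric.
\end{thm}

\begin{thm}\label{mainpot}
Every compact simple Lie group of rank at least two has a left-invariant metric $g$ with a pair of positive, non-congruent isospectral potentials $\phi,\psi$ such that the conformally equivalent metrics $\phi g$ and $\psi g$ are isospectral and not isometric.
\end{thm}

Milnor's flat tori \cite{Mi} and the manifolds obtained by Sunada's method \cite{Su} are locally isometric to their isospectral partners. Closed examples with different local geometry were first found by Gordon \cite{Go}, whose argument grew into the method of torus actions. A typical application of that method starts from linear maps $j$ of an abelian Lie algebra into a compact one, varied so that each value $j(z)$ stays in one adjoint orbit. Gordon and Wilson \cite{GW} obtained multiparameter families of such maps $\R^2\to\mathfrak{so}(m)$ by counting dimensions.

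Schueth \cite{Sch} brought the method to compact Lie groups. She constructed one-parameter isospectral deformations of left-invariant metrics on $SO(n)$ and $\mathrm{Spin}(n)$ for $n\geq8$, and on $SU(n)$ for $n\geq6$. The smallest group among her examples is the ten-dimensional $SU(3)\times T^2$. Proctor \cite{Pr} proved a general nonisometry criterion for these metrics and obtained multiparameter deformations on $SO(n)$ and $\mathrm{Spin}(n)$ ($n=9$, $n\geq11$), on $SU(n)$ ($n\geq8$), and on $Sp(n)$ ($n\geq4$). Her parameter counts are asymptotic to $\frac12\dim G$. Isospectral potentials and conformally equivalent isospectral metrics were constructed by Gordon and Schueth \cite{GSch} on orthogonal, spin and unitary groups, beginning with $SO(14)$, $\mathrm{Spin}(14)$ and $SU(9)$, and by Proctor on symplectic groups, beginning with $Sp(6)$. To our knowledge these ranges and counts have not been improved since.

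Later work on left-invariant metrics has mostly concerned rigidity. Gordon, Schueth and Sutton \cite{GSS} showed that bi-invariant metrics are spectrally isolated among left-invariant ones. On $SU(2)$ and on $SO(3)$, isospectral left-invariant metrics are isometric, by results of Schmidt and Sutton (see \cite{LSS}) and of Lauret \cite{La}. Thus rank one must be excluded from Theorem~\ref{main}(a), and the existence of isospectral pairs is now decided for every compact simple Lie group except $SU(3)$ and $PSU(3)$. We do not settle these two cases. Nor do we decide whether continuous families exist in ranks two and three.

Part (a) rests on a source of isospectrality other than torus actions. An irreducible representation of $\su(2)\oplus\su(2)$ splits under the diagonal subalgebra into a string of summands. Changing the sign of every second summand turns certain left-invariant Laplacians into others. Parts (b) and (c) use Schueth's construction. For (b) we apply the count of Gordon and Wilson to centralizers of two-dimensional tori. For (c) we use tori of dimension about $\sqrt{2n}$ and a special class of maps $j$. Theorem~\ref{mainpot} follows the scheme of \cite{GSch}, with complex conjugation in the representations of $\su(2)$ taking the place of the maps $j$. Our nonisometry proofs on simple groups use, as Proctor's do, a theorem of Ochiai and Takahashi.

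Section~\ref{constructions} contains the constructions, and Section~\ref{examples} the examples for Theorem~\ref{main}. Section~\ref{nonisometry} shows that the examples are nontrivial. Theorem~\ref{mainpot} is proved in Section~\ref{potentials}.

\section{Constructions of Metrics and Intertwining Operators}\label{constructions}

Let $G$ be a compact connected semisimple Lie group with Lie algebra $\fg$. Let $g_0=\langle\cdot,\cdot\rangle$ be the bi-invariant metric given by the negative of the Killing form, and let $\Delta_0$ be its Laplacian. All automorphisms of $\fg$ preserve $g_0$. Representations of subalgebras of $\fg$ are understood to be complex, finite-dimensional and skew-Hermitian, unless we say otherwise.

\begin{notation}\label{tensors}
Let $\fl\subset\fg$ be a subalgebra. We write $XY$ for the element $\frac12(X\otimes Y+Y\otimes X)$ of $S^2\fl$. Given a basis $\{E_a\}$ of $\fl$, each $S\in S^2\fl$ has the form $\sum s_{ab}E_aE_b$ for a unique symmetric matrix $(s_{ab})$. A representation $\pi$ of $\fl$ assigns to $S$ the Hermitian operator $\pi(S)=\sum s_{ab}\pi(E_a)\pi(E_b)$. We put $C_\fl=\sum E_a^2$ for a $g_0$-orthonormal basis. This Casimir element acts as a scalar in each irreducible representation of $\fl$.

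We call $S$ \emph{positive on $\fl$} if $(s_{ab})$ is positive definite. In that case $S$ determines $\fl$, which is the image of $S$ viewed as a map $\fg^*\to\fg$. We then let $g_S$ be the left-invariant metric on $G$ whose dual inner product on $\fg^*$ is $C_\fg+S$. Since $G$ is unimodular, the Laplacian of $g_S$ is
\begin{equation}\label{laplacian}
\Delta_S=\Delta_0-\sum s_{ab}E_aE_b,
\end{equation}
where the $E_a$ act as left-invariant vector fields. Note that $g_{tS}\to g_0$ as $t\to0^+$.
\end{notation}

\begin{defn}
Tensors $S,S'\in S^2\fl$ are \emph{isospectral} if $\pi(S)$ and $\pi(S')$ have the same eigenvalues, with multiplicities, for every irreducible representation $\pi$ of $\fl$. They are \emph{equivalent} if $S'=\gamma S$ for some $\gamma\in\Aut(\fg)$.
\end{defn}

Both relations are unaffected when $S$ and $S'$ are multiplied by the same $t>0$. The next statement is a routine use of the right regular representation; compare the algebraic approach in \cite[Chapter~3]{Sch}.

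\begin{prop}\label{transfer}
Let $S,S'$ be isospectral and positive on $\fl$, and let $L\subset G$ be the connected subgroup with Lie algebra $\fl$. There is a unitary operator $U$ on $L^2(G)$, mapping $C^\infty(G)$ onto itself, such that $U\Delta_S=\Delta_{S'}U$ and such that $U$ commutes with multiplication by every smooth right $L$-invariant function. In particular, $g_S$ and $g_{S'}$ are isospectral.
\end{prop}

\begin{proof}
The eigenspaces of $\Delta_0$ are finite-dimensional and invariant under right translations. Hence, under the right action of $L$, we have a Hilbert sum $L^2(G)=\bigoplus_\pi V_\pi\otimes M_\pi$, where the $(\pi,V_\pi)$ are inequivalent irreducible representations and the $M_\pi$ are multiplicity spaces. Choose unitary operators $U_\pi$ on $V_\pi$ with $U_\pi\pi(S)=\pi(S')U_\pi$, and set $U=\bigoplus U_\pi\otimes1$.

By Schur's lemma, a bounded operator commuting with $L$ has the form $\bigoplus1\otimes B_\pi$ and so commutes with $U$. This applies to the multiplication operators in the statement and to the eigenprojections of $\Delta_0$. Thus $U$ preserves each eigenspace of $\Delta_0$, the Sobolev norms defined by $\Delta_0$, and $C^\infty(G)$. By \eqref{laplacian}, the identity $U\Delta_S=\Delta_{S'}U$ holds on each eigenspace of $\Delta_0$, and it extends to $C^\infty(G)$ by continuity.
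\end{proof}

We have three sources of isospectral tensors. For the first, let $\fl=\su(2)\oplus\su(2)$. Choose bases $X_1,X_2,X_3$ and $Y_1,Y_2,Y_3$ of the two ideals such that $[X_a,X_b]=X_c$ and $[Y_a,Y_b]=Y_c$ for each cyclic permutation $(a,b,c)$ of $(1,2,3)$. For such $(a,b,c)$, put
\[
J_a=X_a+Y_a\in\fl,\qquad K_a=X_bY_c-X_cY_b\in S^2\fl .
\]

\begin{thm}\label{parity}
For all real $\alpha,\beta,\lambda_a,\mu_a$, the two tensors
\[
S_\pm=\alpha\sum_aX_a^2+\beta\sum_aY_a^2+\sum_a\lambda_aJ_a^2\ \pm\ \sum_a\mu_aK_a
\]
are isospectral.
\end{thm}

\begin{proof}
An irreducible representation $V$ of $\fl$ is a tensor product of irreducible representations of the two ideals, say of dimensions $m+1$ and $n+1$. We use the same letters for elements of $\fl$ or $S^2\fl$ and for their actions on $V$. The $J_a$ span the diagonal copy of $\su(2)$, under which the Clebsch--Gordan formula gives
\[
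V=W_{m+n}\oplus W_{m+n-2}\oplus\dots\oplus W_{|m-n|},
\]
with $W_k$ irreducible of dimension $k+1$. Put $W_k=0$ for all other $k$. Let $\sigma$ be the involution of $V$ which equals $(-1)^{(m+n-k)/2}$ on $W_k$. It commutes with each $J_a$, and with the scalar operators $\sum X_a^2$ and $\sum Y_a^2$. It therefore suffices to show that $\sigma$ anticommutes with each $K_a$, for then $\sigma S_+\sigma^{-1}=S_-$.

Under the diagonal subalgebra, the span of the $X_a$ is the adjoint representation, and the map $X\otimes w\mapsto Xw$ is equivariant. The Clebsch--Gordan formula thus also gives
\begin{equation}\label{shift}
X_aW_k\subset W_{k-2}\oplus W_k\oplus W_{k+2}.
\end{equation}
The operator $\Omega=\sum J_a^2$ is scalar on each $W_k$, and it differs from $2\sum X_aY_a$ by a scalar on $V$. For cyclic $(a,b,c)$ we obtain
\[
[\Omega,X_a]=2[X_b,X_a]Y_b+2[X_c,X_a]Y_c=-2X_cY_b+2X_bY_c=2K_a.
\]
In a commutator with $\Omega$, the block from $W_k$ to $W_k$ is zero. Together with \eqref{shift}, this shows that $K_aW_k\subset W_{k-2}\oplus W_{k+2}$. Hence $\sigma K_a=-K_a\sigma$.
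\end{proof}

The second source is Schueth's construction, which we restate for tensors.

\begin{notation}\label{jmaps}
Let $\fl=\fh\oplus\fk\subset\fg$, where $\fh\ne0$ is abelian, $\fk\neq0$ is semisimple, and $[\fh,\fk]=0$. Then $\fh$ is orthogonal to $\fk=[\fk,\fk]$. For a linear map $j:\fh\to\fk$ put
\[
S_j=C_\fl+2\sum_aZ_a\,j(Z_a),
\]
where $\{Z_a\}$ is any orthonormal basis of $\fh$. This tensor is positive on $\fl$ when the operator norm $\|j\|$ is less than $1$. As in \cite{GW,GSch}, maps $j,j'$ are called \emph{isospectral} if, for each $z\in\fh$, some inner automorphism of $\fk$ carries $j(z)$ to $j'(z)$.
\end{notation}

\begin{lemma}[cf.\ \cite{Sch}]\label{torus}
If $j$ and $j'$ are isospectral, then so are $S_j$ and $S_{j'}$.
\end{lemma}

\begin{proof}
For an irreducible representation $\pi$ of $\fl$ there is $z\in\fh$ with $\pi(Z)=i\langle z,Z\rangle$ for all $Z\in\fh$. Thus $\pi(S_j)=\pi(C_\fl)+2i\,\pi(j(z))$. The first term is scalar, and $\pi(j(z))$ is conjugate to $\pi(j'(z))$.
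\end{proof}

\begin{remark}
The term $C_\fl$ plays no part in Lemma~\ref{torus}. We include it so that $\fl$ can be recovered from $S_j$. This spares us the study of maximal tori of isometry groups made in \cite{Pr}.
\end{remark}

\begin{remark}
Lemma~\ref{torus} yields only equivalent tensors if $\fg$ has rank at most three. In that case either $\dim\fh=1$, or $\dim\fh=2$ and $\fk=\su(2)$. In both situations isospectral maps differ by a single inner automorphism. In the second, this is because two pairs of vectors in $\R^3$ with the same Gram matrix differ by a rotation.
\end{remark}

The third source is the time reversal symmetry familiar from quantum mechanics.

\begin{lemma}\label{reversal}
Let $\fl=\su(2)\oplus\fz$ with $\fz$ abelian, and let $\tau$ be the automorphism of $\fl$ which is $1$ on $\su(2)$ and $-1$ on $\fz$. Then every $S\in S^2\fl$ is isospectral to $\tau S$.
\end{lemma}

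\begin{proof}
In an irreducible representation $\pi$ of $\fl$, the elements of $\fz$ act as imaginary scalars. Representations of $\su(2)$ are self-conjugate, so some antilinear bijection $\Theta$ commutes with $\pi(\su(2))$. Then $\Theta\pi(X)\Theta^{-1}=\pi(\tau X)$ for all $X\in\fl$, whence $\Theta\pi(S)\Theta^{-1}=\pi(\tau S)$. Since the eigenvalues are real, $\Theta$ maps each eigenspace of $\pi(S)$ onto the eigenspace of $\pi(\tau S)$ with the same eigenvalue.
\end{proof}

\section{Examples of Isospectral Pairs and Families of Metrics}\label{examples}

Our families come from the following form of the dimension count of Gordon and Wilson \cite{GW}. It produces inequivalent tensors. That the associated metrics are not locally isometric is shown in Section~\ref{nonisometry}.

\begin{thm}\label{families}
In the setting of Notation~\ref{jmaps}, let $E\subset\Hom(\fh,\fk)$ be a linear subspace. Let $\Phi:E\to\R^c$ be a polynomial map such that any two maps in the same fiber of $\Phi$ are isospectral. Suppose that
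\[
d=\dim E-c-\dim\fk>0 .
\]
Then there is a nonempty Zariski open set $\mathcal O\subset E$ with the following property. Each $j_0\in\mathcal O$ with $\|j_0\|<1$ lies in a smoothly embedded $d$-dimensional ball $\mathcal B\subset E$ such that the tensors $S_j$, $j\in\mathcal B$, are positive on $\fl$, isospectral, and pairwise inequivalent.
\end{thm}

\begin{proof}
Let $N$ be the compact group of automorphisms of $\fg$ which preserve $\fl$. It preserves the center $\fh$ and the derived algebra $\fk$ of $\fl$. Hence it acts linearly on $\Hom(\fh,\fk)$ by $j\mapsto\gamma j\gamma^{-1}$, and $\gamma S_j=S_{\gamma j\gamma^{-1}}$. If $S_j$ and $S_{j'}$ are positive on $\fl$, any automorphism of $\fg$ carrying one to the other belongs to $N$. So they are equivalent exactly when $j$ and $j'$ lie in the same $N$-orbit.

These orbits have dimension at most $\dim\fk$. Indeed, an element of the Lie algebra of $N$ has the form $\ad X$ with $X\in\fg$, and it preserves $\fh$ and $\fk$. It vanishes on $\fh$, since $\langle[X,Z],Z'\rangle=\langle X,[Z,Z']\rangle=0$ for $Z,Z'\in\fh$. On $\fk$ it is a derivation, and therefore an inner derivation.

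The invariant polynomials of a compact linear group form a finitely generated algebra and separate orbits. So there is a polynomial map $P:\Hom(\fh,\fk)\to\R^s$ whose nonempty fibers are the $N$-orbits. Let $\mathcal O\subset E$ be the set on which the differentials of $\Phi$ and of $(\Phi,P|_E)$ both attain their maximal ranks, say $a$ and $b$. Then $a\leq c$. The fibers of $(\Phi,P)$ in $\mathcal O$ are submanifolds of dimension $\dim E-b$, each contained in an orbit. Hence $b\geq\dim E-\dim\fk$.

The fiber of $\Phi|_{\mathcal O}$ through $j_0$ is a submanifold on which $P$ has rank $b-a\geq d$. It therefore contains a small $d$-dimensional ball through $j_0$ on which $P$ is injective and $\|j\|<1$. By Lemma~\ref{torus}, this ball has the required properties.
\end{proof}

\begin{example}\label{pairs} Isospectral pairs on groups containing $\su(2)\oplus\su(2)$.

Every compact simple Lie algebra other than $\su(2)$ and $\su(3)$ contains a subalgebra $\fl\cong\su(2)\oplus\su(2)$. To find one, it is enough to have two orthogonal roots whose sum and difference are not roots. In rank at least three, take two nonadjacent simple roots. In type $B_2$ take two orthogonal long roots, and in type $G_2$ take a long root and a short root orthogonal to it.

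Let $G$ be a compact simple group with such a subalgebra, or let $G=SU(2)\times SU(2)$. For $\beta>1$, put
\[
S_\pm=\sum_aX_a^2+\beta\sum_aY_a^2+J_1^2+2J_2^2+3J_3^2\pm(K_1+K_2+K_3).
\]
In the basis $X_1,X_2,X_3,Y_1,Y_2,Y_3$, the matrix of $S_\pm$ is
\begin{equation}\label{matrix}
\begin{bmatrix}I+A&A\pm B\\A\mp B&\beta I+A\end{bmatrix},\qquad
A=\diag(1,2,3),\quad
B=\frac12\begin{bmatrix}0&1&-1\\-1&0&1\\1&-1&0\end{bmatrix}.
\end{equation}
The terms in $A$ form a positive semidefinite matrix, and $\|B\|=\sqrt3/2<1$. So $S_\pm$ is positive on $\fl$. By Theorem~\ref{parity} and Proposition~\ref{transfer}, the metrics $g_{tS_+}$ and $g_{tS_-}$ are isospectral for every $t>0$.
\end{example}

\begin{example}\label{levi} Isospectral families in rank at least four.

Let $\fg$ be simple of rank $\ell\geq4$, with Cartan subalgebra $\ft$. Delete two nodes from its Dynkin diagram. The remaining simple roots determine a semisimple subalgebra $\fk$ of rank $\ell-2$. Their common kernel $\fh\subset\ft$ is two-dimensional and commutes with $\fk$. If $\fk$ has $\nu$ positive roots, then $\dim\fk=2\nu+\ell-2$.

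The polynomials on $\fk$ invariant under inner automorphisms separate adjoint orbits. By Chevalley's theorem they are generated by homogeneous polynomials $p_1,\dots,p_{\ell-2}$ whose degrees add up to $\nu+\ell-2$. Let $E=\Hom(\fh,\fk)$, and let $\Phi(j)$ be the list of coefficients of the binary forms $p_a\circ j$. Each fiber of $\Phi$ consists of isospectral maps, and
\[
c=\sum_a(\deg p_a+1)=\nu+2(\ell-2).
\]
Theorem~\ref{families} applies with $d=\dim\fk-c=\nu-(\ell-2)$, provided that this number is positive. Table~\ref{dims} lists our choices of $\fk$.

\begin{table}[ht]
\begin{center}
\begin{tabular}{|l|l|l|l|}
\hline
$\fg$&$\fk$&$\nu$&$d$\\ \hline
$A_\ell$, $\ell\geq4$&$A_{\ell-2}$&$(\ell-1)(\ell-2)/2$&$(\ell-2)(\ell-3)/2$\\ \hline
$B_\ell$, $C_\ell$, $\ell\geq4$&$B_{\ell-2}$, $C_{\ell-2}$&$(\ell-2)^2$&$(\ell-2)(\ell-3)$\\ \hline
$D_4$&$A_2$&$3$&$1$\\ \hline
$D_\ell$, $\ell\geq5$&$D_{\ell-2}$&$(\ell-2)(\ell-3)$&$(\ell-2)(\ell-4)$\\ \hline
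$F_4$&$B_2$&$4$&$2$\\ \hline
$E_6$&$D_4$&$12$&$8$\\ \hline
$E_7$&$D_5$&$20$&$15$\\ \hline
$E_8$&$E_6$&$36$&$30$\\ \hline
\end{tabular}
\end{center}
\medskip
\caption{Numbers of parameters in Theorem~\ref{main}(b).}\label{dims}
\end{table}
\end{example}

\begin{remark}
The values for $B_\ell$ and $C_\ell$ are those of \cite{Pr}, and the value for $D_4$ is that of \cite{Sch}. The other classical values are larger than the earlier ones. For instance, we obtain a deformation on $SU(5)$, and families with $3$, $6$ and $3$ parameters on $SU(6)$, $SU(7)$ and $SO(10)$, where those papers give one parameter.
\end{remark}

\begin{example}\label{gram} Larger families on the classical groups.

When $\dim\fh$ is large, prescribing all the forms $p_a\circ j$ imposes too many conditions. We restrict instead to maps $j$ for which quadratic conditions suffice. The freedom that remains is the familiar nonuniqueness of the Gram matrix of a sum of squares (see \cite{CLR}).

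Let $\F$ be $\R$, $\mathbb C$ or $\mathbb H$, let $f=\dim_\R\F$, and let $\fg_n$ be $\mathfrak{so}(n)$, $\su(n)$ or $\mathfrak{sp}(n)$ accordingly. Thus $\dim\fg_n=fn^2/2+O(n)$. Take positive integers $p,q,r$ with $p>q$. Assume that $p+q+2r\leq n$ if $\F=\R$, and that $p+q+r\leq n$ otherwise. Then the diagonal block $\fk=\fg_{p+q}$ of $\fg=\fg_n$ commutes with an $r$-dimensional abelian subalgebra $\fh$.

Let $E$ consist of the maps
\[
j_M(z)=\begin{bmatrix}0&-M(z)^*\\M(z)&0\end{bmatrix},
\]
where $M$ is a real linear map from $\fh$ to the $p\times q$ matrices over $\F$. Let $\Phi(j_M)$ be the quadratic map $z\mapsto M(z)^*M(z)$ from $\fh$ to the Hermitian $q\times q$ matrices.

Suppose that $\Phi(j_M)=\Phi(j_{M'})$, and fix $z$. The rule $M(z)v\mapsto M'(z)v$ is a well-defined $\F$-linear isometry between subspaces of $\F^p$. It extends to an $\F$-linear isometry $T$ of $\F^p$. These subspaces are proper because $p>q$, so for $\F=\R$ or $\mathbb C$ we can arrange that $\det T=1$. Conjugation by $\diag(I_q,T)$ is then an inner automorphism of $\fk$ carrying $j_M(z)$ to $j_{M'}(z)$. Hence Theorem~\ref{families} applies whenever the number
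\begin{equation}\label{count}
d=fpqr-\frac{r(r+1)}2\Big(q+\frac{fq(q-1)}2\Big)-\dim\fg_{p+q}
\end{equation}
is positive.

For large $n$, choose $q=r=\lfloor\sqrt{2n}\rfloor$ and $p=n-3r$. Up to errors $O(n^{3/2})$, the three terms in \eqref{count} are $2fn^2$, $fn^2$ and $fn^2/2$. Therefore
\[
d=fn^2/2-O(n^{3/2})=\dim\fg_n-O(n^{3/2}).
\]
Other choices can be better for a given $n$. On $SU(1000)$, for example, $(p,q,r)=(905,25,70)$ gives $749{,}476$ parameters, while the bound in \cite{Pr} is $495{,}508$.
\end{example}

\section{Nonisometry of the Examples}\label{nonisometry}

Write $L_x$ and $R_x$ for left and right translation by $x$, and $I_0(g)$ for the identity component of the isometry group of a metric $g$.

\begin{thm}[\cite{OT}]\label{ochiai}
If $g$ is a left-invariant metric on a compact simple Lie group $G$, then $I_0(g)\subset\{L_xR_y\mid x,y\in G\}$.
\end{thm}

The following consequence is essentially \cite[Proposition~4.2]{Pr}. We give the argument because part of it is needed again for $S^3\times S^3$.

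\begin{prop}\label{isometries}
Let $G$ be a compact simple Lie group, and let $S,S'$ be positive on a nonzero proper subalgebra of $\fg$. Every isometry $F:(G,g_S)\to(G,g_{S'})$ has the form $L_x\circ\gamma$, where $\gamma\in\Aut(G)$ and $\gamma S=S'$. Moreover, if $g_S$ and $g_{S'}$ are locally isometric, then $S$ and $S'$ are equivalent.
\end{prop}

\begin{proof}
We may assume that $F(e)=e$. By Theorem~\ref{ochiai}, the Lie algebra of $I_0(g_S)$ is a subalgebra of $\fg\oplus\fg$ containing the algebra $\fg\oplus0$ of the left translations. So it has the form $\fg\oplus\fs$. As $C_\fg+S$ is not a multiple of $C_\fg$, the metric is not bi-invariant, and $\fs\neq\fg$. Thus $\fg\oplus0$ is the only simple ideal of dimension $\dim\fg$. The same holds for $S'$. It follows that $F$ normalizes the group of left translations.

Evaluation at $e$ now gives $FL_xF^{-1}=L_{F(x)}$, so $F$ is an automorphism. It carries $C_\fg+S$ to $C_\fg+S'$ and fixes $C_\fg$. Hence it carries $S$ to $S'$.

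Finally, left-invariant metrics are complete and real analytic. A local isometry therefore extends to an isometry of the universal covers. The universal cover of $G$ is again a compact simple group, and the first assertion applies to it.
\end{proof}

\begin{lemma}\label{inequivalent}
The tensors $S_+$ and $S_-$ of Example~\ref{pairs} are not equivalent.
\end{lemma}

\begin{proof}
An automorphism of $\fg$ carrying $S_+$ to $S_-$ preserves $\fl$. In the basis used in \eqref{matrix}, its restriction to $\fl$ is given by a pair $T_1,T_2\in SO(3)$, possibly followed by the interchange of the two ideals. The diagonal blocks in \eqref{matrix} have different traces, so the interchange does not occur. Thus
\[
T_1AT_1^t=A,\qquad T_2AT_2^t=A,\qquad T_1(A+B)T_2^t=A-B .
\]
Since $A$ has distinct eigenvalues, $T_1$ and $T_2$ are diagonal with entries $\pm1$. The diagonal entries of the last equation give $T_1=T_2=\diag(\epsilon_1,\epsilon_2,\epsilon_3)$. Its other entries give $\epsilon_1\epsilon_2=\epsilon_2\epsilon_3=\epsilon_3\epsilon_1=-1$. This is impossible, because the product of these three numbers is a square.
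\end{proof}

Theorem~\ref{ochiai} does not cover $S^3\times S^3$. There we use the Ricci tensor to control the isometry group.

\begin{prop}\label{sixdim}
Let $G=SU(2)\times SU(2)$, and fix a sufficiently large $\beta$ in Example~\ref{pairs}. Then $g_{tS_+}$ and $g_{tS_-}$ are not locally isometric for any sufficiently small $t>0$.
\end{prop}

\begin{proof}
Use $g_0$ to regard $S=S_\pm$ as an endomorphism of $\fg$, with $3\times3$ blocks $S_{kl}$. In the orthonormal basis $X_a/\sqrt2$, $Y_a/\sqrt2$, its matrix is twice \eqref{matrix}. Put $Q=I+tS$, so that $g_{tS}=\langle Q^{-1}\cdot,\cdot\rangle$. The standard formula for the Ricci form of a unimodular group \cite[7.38]{Be} becomes
\[
\ric_t(W,W)=\tfrac12\langle W,W\rangle+\tfrac12\tr\big(Q\ad_WQ^{-1}\ad_W\big)-\tfrac14\tr\big((Q\ad_{Q^{-1}W})^2\big).
\]
At $t=0$ its value is $\frac14\langle W,W\rangle$, and its derivative is
\[
-\tfrac12\tr(S\ad_W^2)-\tfrac12\langle SW,W\rangle .
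\]
If $W$ has coordinates $(w_1,w_2)\in\R^3\oplus\R^3$, then $\ad_W^2$ is block diagonal with blocks $\frac12(w_kw_k^t-|w_k|^2I)$. The Ricci endomorphism of $g_{tS}$ is $Q$ times the matrix of $\ric_t$. It therefore equals
\[
\frac14I-\frac t4\begin{bmatrix}2S_{11}-(\tr S_{11})I&S_{12}\\S_{21}&2S_{22}-(\tr S_{22})I\end{bmatrix}+O(t^2).
\]
By \eqref{matrix}, this is $\frac14I-\frac t2D_\pm+O(t^2)$, where
\[
D_\pm=\begin{bmatrix}2A-7I&A\pm B\\A\mp B&2A-(\beta+6)I\end{bmatrix}.
\]
As $\beta\to\infty$, the off-diagonal blocks stay fixed while the gap between the spectra of the diagonal blocks tends to infinity. So the eigenvalues of $D_\pm$ differ by $o(1)$ from $-1,-3,-5,-\beta,-\beta-2,-\beta-4$. Fix $\beta$ so large that they are distinct.

For small $t>0$, both Ricci endomorphisms then have simple eigenvalues. An isometry fixing $e$ is determined by its differential, which preserves the six eigenlines. So the isotropy groups are finite, and $I_0(g_{tS_\pm})$ is the group of left translations. Since $G$ is simply connected, a local isometry between the two metrics would extend to a global one, and this would normalize the left translations. As in the proof of Proposition~\ref{isometries}, the tensors $S_+$ and $S_-$ would be equivalent. This contradicts Lemma~\ref{inequivalent}.
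\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Part (a) follows from Example~\ref{pairs}, Lemma~\ref{inequivalent}, and Propositions~\ref{isometries} and~\ref{sixdim}. For (b) and (c), Examples~\ref{levi} and~\ref{gram} provide balls $\mathcal B$ of the stated dimensions, as in Theorem~\ref{families}. The subalgebra $\fl$ is proper because its center is nonzero. For any fixed $t>0$, the metrics $g_{tS_j}$, $j\in\mathcal B$, are isospectral by Proposition~\ref{transfer}, and no two are locally isometric by Proposition~\ref{isometries}. In all cases the metrics tend to $g_0$ as $t\to0$.
\end{proof}

\section{Isospectral Potentials and Conformally Equivalent Metrics in Rank at Least Two}\label{potentials}

As in \cite{GSch}, we look for two metrics which are related both by an automorphism and by an intertwining operator. We then choose a function which is respected by the operator and moved by the automorphism.

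\begin{example}\label{potexample}
Let $G$ be a compact simple Lie group of rank at least two. Choose a Cartan subalgebra $\ft$ and a root, and let $\fz\subset\ft$ be the kernel of that root. The centralizer of $\fz$ in $\fg$ is $\fl=\su(2)\oplus\fz$, where $\su(2)$ is the subalgebra attached to the root. It is the Lie algebra of a closed connected proper subgroup $L$.

The Chevalley involution of $\fg$ equals $-1$ on $\ft$. Its lift to the simply connected group inverts the center, so it defines an automorphism of $G$. It preserves $\su(2)$, all of whose automorphisms are inner. Composing it with conjugation by a suitable element of $\exp\su(2)$, we obtain $\tau\in\Aut(G)$ which acts as $1$ on $\su(2)$ and as $-1$ on $\fz$.

Let $X_1,X_2,X_3$ be a basis of $\su(2)$ as in Section~\ref{constructions}. Take $Z\in\fz$ nonzero and so small that
\[
S=C_\fz+X_1^2+2X_2^2+3X_3^2+Z(X_1+X_2+X_3)
\]
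is positive on $\fl$, and put $g=g_S$. We have
\begin{equation}\label{chiral}
\tau S\neq\Ad(x)S\qquad\text{for all }x\in L.
\end{equation}
Indeed, $\Ad(x)$ is trivial on $\fz$ and acts on $\su(2)$ by a matrix $T\in SO(3)$. Equality would force $T$ to commute with $\diag(1,2,3)$ and to send $(1,1,1)$ to its negative. Then $T=-I$, which is not in $SO(3)$.

Give $G/L$ the metric induced by $g_0$. Choose a point $y_0$, an orthonormal basis $\{e_a\}$ at $y_0$, and $\delta>0$ less than the injectivity radius. Put $y_a=\exp_{y_0}(\delta e_a)$. Only the identity isometry fixes $y_0$ and all the $y_a$. By adding bump functions with disjoint supports to the constant $1$, we obtain a smooth positive function $\phi$ whose strict local maxima are exactly these points, and whose values there are distinct. No nontrivial isometry of $G/L$ preserves $\phi$. We regard $\phi$ as a right $L$-invariant function on $G$ and set $\psi=\phi\circ\tau$.
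\end{example}

To compare the conformal metrics we use the theorem of Lelong-Ferrand and Obata \cite{LF,Ob}: if a closed connected Riemannian manifold of dimension at least three is not conformally diffeomorphic to a round sphere, then its conformal group preserves some metric in the conformal class.

\begin{proof}[Proof of Theorem~\ref{mainpot}]
We use the data of Example~\ref{potexample} and put $g'=g_{\tau S}$. By Lemma~\ref{reversal} and Proposition~\ref{transfer}, there is a unitary operator $U$ which intertwines $\Delta_g$ with $\Delta_{g'}$ and commutes with multiplication by smooth right $L$-invariant functions. It intertwines $\hbar^2\Delta_g+\phi$ with $\hbar^2\Delta_{g'}+\phi$. The isometry $\tau:(G,g)\to(G,g')$ pulls the latter operator back to $\hbar^2\Delta_g+\psi$. So $\phi$ and $\psi$ are isospectral potentials.

Next let $u=\phi^{(\dim G-2)/4}$. For $v\in C^\infty(G)$,
\[
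\Delta_{\phi g}v=\frac1{\phi u}\big(\Delta_g(uv)-v\,\Delta_gu\big),
\]
and likewise for $g'$. Since $u$ is right $L$-invariant, \eqref{laplacian} gives $\Delta_gu=\Delta_0u=\Delta_{g'}u$, and this function is right $L$-invariant as well. Hence $U\Delta_{\phi g}=\Delta_{\phi g'}U$. As $\tau^*(\phi g')=\psi g$, the metrics $\phi g$ and $\psi g$ are isospectral.

Suppose that $\psi=\phi\circ F$ for an isometry $F$ of $g$. By Proposition~\ref{isometries}, $F=L_x\circ\gamma$ with $\gamma S=S$, and so $\gamma(L)=L$. Both $F$ and $\tau$ thus induce isometries of $G/L$, and these coincide by the choice of $\phi$. Evaluation at the coset $eL$ shows that $x\in L$. Comparing differentials there, we see that $\Ad(x)\gamma$ and $\tau$ agree on $\fl^\perp$. The subalgebra generated by $\fl^\perp$ is normalized by both $\fl$ and $\fl^\perp$. It is therefore a nonzero ideal, and equals $\fg$. Hence $\tau=\Ad(x)\gamma$ on $\fg$, and $\tau S=\Ad(x)S$, contrary to \eqref{chiral}. The potentials are therefore not congruent.

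Finally, suppose that $F^*(\phi g)=\psi g$ for a diffeomorphism $F$. Then $F$ is a conformal transformation of $(G,g)$. The manifold $G$ is not a sphere, because $\dim G>3$ and $H^3(G;\R)\neq0$. So the conformal group preserves a metric $e^wg$. This group contains the left translations, which forces $w$ to be constant. Thus $F$ is an isometry of $g$, and $\phi\circ F=\psi$. We have just shown that this is impossible.
\end{proof}

\end{document}
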